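\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tri}{|\!|\!|}
\newcommand{\wick}[1]{{:}#1{:}}
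\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}\ }

\allowdisplaybreaks

\title{A converse to the renormalization theorem\\ for subcritical singular SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theory of regularity structures assigns to each subcritical singular SPDE a finite dimensional family of renormalized solutions. We prove a converse for distribution-valued equations with additive Gaussian noise, in any dimension and in the whole subcritical regime without variance blow-up. We start from an arbitrary translation invariant relation between a field and a force, not given by any formula. We assume only that, at small scales, the corresponding equation has a unique solution which is Lipschitz and local in the data and polynomially close to the linear solution. We show that every such equation is a limit of classical equations whose nonlinearities are deterministic differential polynomials, that two such equations either coincide or differ to leading order by a Wick polynomial, and that every relevant homogeneous Wick polynomial occurs. Thus these equations are classified by the relevant coupling constants. In particular, we obtain an axiomatic characterization of the renormalized cubic heat equation in three dimensions. The proof uses neither trees nor diagrams.
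\end{abstract}

\section{Introduction}

Random fields near a Gaussian fixed point are often described by singular stochastic PDEs
\begin{align}\label{eq:intro1}
\mcL u=F(u)+\xi,
\end{align}
where $\xi$ is a Gaussian noise and $u$ is only a distribution. When $F$ is a subcritical polynomial in $u$ and its derivatives, the theory of regularity structures \cite{Hai14, BHZ19, CH16, BCCH21} gives a meaning to \eqref{eq:intro1}. After regularization and addition of divergent counterterms, the classical solutions converge, and the limit depends on finitely many constants. We call this the \emph{renormalization theorem}. Its proof has been simplified considerably. Hoshino \cite{Hos23}, following Otto and Weber \cite{OW19}, derived its two main analytic ingredients from a semigroup of smoothing operators, and its probabilistic part now follows by induction from a spectral gap inequality \cite{LOTT24, HS24, BH23}. Other approaches use paracontrolled calculus \cite{GIP15} or the renormalization group \cite{Kup16, KM17, Duc21}.

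All these works start from a formula for $F$. The importance of the resulting objects, however, rests on a belief in the opposite direction. In Wilson's picture \cite{WK74}, the local theories which look like a given Gaussian field at small scales are parametrized by the relevant coupling constants. Hairer \cite[Section 2]{Hai18} describes the same expectation for singular SPDEs. It is therefore natural to ask whether renormalized polynomial equations exhaust the local subcritical equations, or whether there are others which come from no formula.

Several known results are related to this question. Weak universality theorems \cite{HQ18, HX18} identify the limits of given families of microscopic equations. Tempelmayr \cite{Tem23} characterizes the model of a given equation without using approximations. There are axiomatic characterizations of individual objects, such as the Gaussian free field \cite{BPR20} and the stochastic heat flow \cite{Tsa24}. In deterministic analysis, the theorems of Peetre \cite{Pee59} and Slov\'ak \cite{Slo88} say that local operators on smooth functions are differential operators, and this has been used to classify the ambiguities in the definition of Wick powers \cite{KhM16}. These theorems do not apply to \eqref{eq:intro1}, because a renormalized nonlinearity is in general not defined on smooth functions. To our knowledge, no nonperturbative classification has been published.

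Our aim is to give such a classification. We regard $F$ simply as a translation invariant set of pairs $(u,g)$, to be read as $g=F(u)$. Let $X$ be the solution of the linear equation, and let $K_\lambda$ be the part of $\mcL^{-1}$ at scales below $\lambda$. The small scale form of \eqref{eq:intro1} is
\begin{align}\label{eq:intro2}
u=X+\varphi+K_\lambda g,\qquad (u,g)\in F,
\end{align}
where the smooth function $\varphi$ represents the larger scales. We call $F$ \emph{admissible} if, almost surely for small $\lambda$, this problem has a unique solution of subcritical size, which is Lipschitz in $\varphi$ and local in $X+\varphi$ (Definition \ref{def:admissible}). We assume no moment bound, no differentiability, and no expansion. Let $\mcP$ be the finite dimensional space of relevant differential polynomials. We prove the following.
\begin{itemize}
\item Two admissible nonlinearities either have the same solutions, or differ to leading order at small scales by a nonzero Wick polynomial (Theorem \ref{thm:rigidity}).
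\item The solutions for any admissible nonlinearity are almost sure limits of solutions of regularized classical equations with deterministic nonlinearities $P_n\in\mcP$ (Theorem \ref{thm:converse}). In particular, they are automatically analytic in $\varphi$.
\item Every homogeneous element of $\mcP$ occurs as a leading difference (Theorem \ref{thm:existence}). Hence admissible nonlinearities are parametrized by $\mcP$ (Theorem \ref{thm:classification}).
\end{itemize}
For the heat equation with white noise in three space dimensions, the odd and reflection symmetric admissible nonlinearities form a two-parameter family of renormalized cubic equations (Corollary \ref{cor:phi43}). The first two results are the main new ones. The existence of renormalized polynomial equations, contained in the third, is known in substance from the works quoted above, but our proof is different.

As in \cite{OW19, Hos23}, we measure distributions by one family of smoothing operators with a composition rule, and we obtain existence and uniqueness by telescoping once a remainder has a high enough order. Since no model is available, we compare the solution maps themselves. These are the effective forces of Kupiainen \cite{Kup16} (see also \cite{FG26}), and we use his recursion between scales. The separation of relevant and irrelevant directions and the tuning of the former are classical, see \cite{BBS19}. The main new ingredient is Proposition \ref{prop:comparison}. We pass from a scale $\mu$ to $\mu^{1-\theta}$ in a single step. This step is short enough that the difference of two equations is transported linearly, and long enough that the difference, which is merely a bounded local functional, averages to a Wick polynomial.

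We state the limits of the result. The noise is additive and Gaussian, and $X$ has positive scaling dimension and nondegenerate covariance. Thus the KPZ equation, logarithmically correlated fields, and multiplicative noise are not treated. All results concern small scales. We identify solutions through classical approximations and do not compare them with modelled distributions.

Section \ref{section:gaussian} contains the estimates for Gaussian fields. Section \ref{section:abstract} introduces admissible nonlinearities and the recursion between scales. We prove the rigidity theorem in Section \ref{section:rigidity} and complete the classification in Section \ref{section:classification}.

\section{Local functionals of a Gaussian field}\label{section:gaussian}

We use without comment Wick's theorem, hypercontractivity, and the Cameron--Martin formula, for which we refer to \cite{Jan97}.

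\subsection{Notations}\label{subsection:notation}

Fix integers $d,N\ge1$ and a scaling $\mfs\in[1,\infty)^d$. For $x\in\bbR^d$, a multiindex $l$, and $\lambda>0$, we set
$$
|\mfs|=\sum_i\mfs_i,\quad |l|_\mfs=\sum_i\mfs_il_i,\quad
\|x\|=\max_i|x_i|^{1/\mfs_i},\quad \langle x\rangle=1+\|x\|,\quad
\lambda^\mfs x=(\lambda^{\mfs_i}x_i)_i.
$$
We work on the torus $\bbT=(\bbR/2\pi\bbZ)^d$, and $B(z,t)$ is the open ball for $\|\cdot\|$. We write $\mcD'$ for the space of $\bbR^N$-valued distributions on $\bbT$, and $\tau_z\psi=\psi(\cdot+z)$. A \emph{homogeneous symbol of degree $a$} is a smooth map $S:\bbR^d\setminus\{0\}\to\bbC^{N\times N}$ with $S(\lambda^\mfs p)=\lambda^aS(p)$ and $S(-p)=\overline{S(p)}$. The linear equation is described by two objects.
\begin{itemize}
\item $K$ is a Fourier multiplier which annihilates constants and has a homogeneous symbol of degree $-\beta<0$.
\item $X$ is a centered stationary Gaussian element of $\mcD'$. Its spectral density $\bbE[\hat X(p)\hat X(p)^*]$ is the identity at $p=0$ and is $S(p)$ otherwise, where $S$ is a positive definite homogeneous symbol of degree $2\Delta-|\mfs|$, and $0<\Delta<|\mfs|/2$.
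\end{itemize}
Thus fields have dimension $\Delta$ and forces have dimension $\alpha:=\Delta+\beta$. We put
$$
\alpha_*:=\alpha\wedge(|\mfs|/2),\qquad y_0:=\alpha-\alpha_*,
$$
and we denote the Cameron--Martin space of $X$ by $\mcH$.

Let $\chi:\bbR^d\to[0,1]$ be smooth and even in each variable, with $\chi(p)=1$ for $\|p\|\le1$ and $\chi(p)=0$ for $\|p\|\ge2$. Let $Q_\lambda$ be the Fourier multiplier $\chi(\lambda^\mfs p)$. Then $Q_\lambda Q_\mu=Q_\lambda$ for $\mu\le\lambda/2$. We set
$$
K_\lambda:=K(1-Q_\lambda),\qquad K_{\lambda,\mu}:=K_\lambda-K_\mu=K(Q_\mu-Q_\lambda).
$$
The kernel of $Q_\lambda$ is the periodization of a Schwartz function rescaled to scale $\lambda$. The kernel of $K_{\lambda,\mu}$ is a sum of such kernels at dyadic scales $t$ between $\mu$ and $\lambda$, with weights $t^\beta$. We measure smooth fields and forces by
$$
\|\varphi\|_\lambda:=\sup_l\,(l!)^{-2}\lambda^{\Delta+|l|_\mfs}\|\partial^l\varphi\|_\infty,\qquad
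|g|_\lambda:=\lambda^\alpha\|Q_{\lambda/2}\,g\|_\infty.
$$
The set $\mcB_\lambda$ of real $\varphi$ with $\|\varphi\|_\lambda\le1$ is compact in $C^\infty$. If $L=\lambda/\mu\ge2$, then
\begin{align}\label{eq:basic}
\|\varphi\|_\mu\le L^{-\Delta}\|\varphi\|_\lambda,\qquad
|g|_\lambda\lesssim L^\alpha|g|_\mu,\qquad
\|K_{\lambda,\mu}g\|_\mu\lesssim L^\beta|g|_\mu.
\end{align}
The last bound follows from $K_{\lambda,\mu}=K_{\lambda,\mu}Q_{\mu/2}$ and Bernstein's inequality. Rescaling an even bump function of Gevrey class $3/2$, we obtain cutoffs $w_{z,t}$ which equal $1$ on $B(z,t)$ and are supported in $B(z,2t)$. For $t\ge\lambda$, Leibniz's rule gives $\|w_{z,t}\varphi\|_\lambda\lesssim\|\varphi\|_\lambda$, where only the suprema over $B(z,2t)$ are needed on the right.

Most statements concern families of objects indexed by a small $\eps>0$ and possibly by further parameters. Implicit constants are uniform over the family. The scales $\lambda,\mu$ in such a statement lie in $[\eps,\eps^c]$ for a fixed $c>0$. A quantity is \emph{negligible} if it is $O(\eps^M)$ for every $M$, and an event is negligible if its probability is. We write
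$$
a\prec b\quad\text{on }\Omega\subset\mcD'
$$
if the event $\{X\in\Omega,\ a>\eps^{-\eta}b\}$ is negligible for every $\eta>0$. For deterministic $a$ and $b$ we always take $\Omega=\mcD'$. If for each fixed $\eta$ we can construct an object satisfying a bound with loss $\eps^{-C\eta}$ outside a negligible event, then by letting $\eta\downarrow0$ slowly with $\eps$ we obtain one object satisfying the bound with $\prec$.

\begin{defi}\label{def:map}
Let $\Omega\subset\mcD'$ be a translation invariant Borel set. A \emph{$\lambda$-map} on $\Omega$ is a map $G:\Omega+\mcB_\lambda\to\mcD'$ which commutes with translations and for which $(X,\varphi)\mapsto G(X+\varphi)$ is Borel. We define two functions of $X\in\Omega$ by
$$
\tri G\tri_\lambda:=\sup_{\varphi\in\mcB_\lambda}|G(X+\varphi)|_\lambda,\qquad
\Lip_\lambda G:=\sup_{\varphi\neq\varphi'\in\mcB_\lambda}\frac{|G(X+\varphi)-G(X+\varphi')|_\lambda}{\|\varphi-\varphi'\|_\lambda}.
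$$
A family of $\lambda$-maps is \emph{local} if, for every $\eta>0$, the quantity $Q_{\lambda/2}\big(G(\psi)-G(\psi')\big)(z)$ is negligible, uniformly over $z$ and over all $\psi,\psi'\in\Omega+\mcB_\lambda$ which coincide on $B(z,\lambda\eps^{-\eta})$.
\end{defi}

For all the maps below, $Q_{\lambda/2}G(X+\varphi)$ turns out to be continuous on the compact set $\mcB_\lambda$. Hence bounds on $\tri G\tri_\lambda$ define translation invariant Borel sets.

\subsection{Wick polynomials}

For a monomial $m(u)=\prod_{j=1}^n\partial^{l_j}u^{i_j}$ with $n\ge0$, we define its dimension and its \emph{exponent} by
$$
[m]:=\sum_j(\Delta+|l_j|_\mfs),\qquad y(m):=\alpha-[m].
$$
For $y\ge y_0$, let $\mcP_y$ be the finite dimensional space of sums $P=\sum_{y(m)>y}c_mm$ with $c_m\in\bbR^N$, and put
$$
\|P\|_\lambda:=\max_m|c_m|\lambda^{y(m)}.
$$
The elements of $\mcP:=\mcP_{y_0}$ are called \emph{relevant}. Thus $m$ is relevant if $[m]<\alpha$ and $[m]<|\mfs|/2$. The first condition is subcriticality, and the second excludes variance blow-up. We say that $P$ is \emph{homogeneous of exponent $\gamma$} if all its monomials have exponent $\gamma$.

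\begin{exam}\label{exam:heat}
Let $\mcL=\partial_t-\nabla^2$ in $D\ge3$ space dimensions, let $K=\mcL^{-1}$, and let $X$ be $K\xi$ plus an independent Gaussian constant, where $\xi$ is a space-time white noise. Then $\mfs=(2,1,\dots,1)$, $\beta=2$, $\Delta=(D-2)/2$, and $y_0=0$. For $D=3$ and $N=1$, the relevant monomials are $1,u,u^2,u^3,u^4,\partial_iu,u\partial_iu$, where $i$ is a spatial index. For $D=3$ and general $N$, they include the terms $u\partial u$ and $u^3$ of the Yang--Mills Langevin dynamic. For $D\ge4$ and suitably colored noise, $\Delta$ takes any value in $(0,1)$ and $u^3$ is relevant. This is the whole subcritical range of the cubic equation.
\end{exam}

\begin{lem}\label{lem:spectral}
Let $Y_1,\dots,Y_n$ be smooth, centered, jointly stationary Gaussian scalar fields. Let $\rho\in(0,1]$, $d_j>0$, and $D=\sum_jd_j<|\mfs|/2$. Suppose that the spectral density of each $Y_j$ is $\lesssim\langle p\rangle^{2d_j-|\mfs|}$, and that of $Y_1$ is $\lesssim(\langle p\rangle+1/\rho)^{2d_1-|\mfs|}$. Then $V=\wick{Y_1\cdots Y_n}$ has spectral density $\lesssim(\langle p\rangle+1/\rho)^{2D-|\mfs|}$. Consequently, $\|Q_{\lambda/2}V(z)\|_{L^2(\bbP)}\lesssim\lambda^{-D}$, and
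$$
\|Q_{\lambda/2}V(z)\|_{L^2(\bbP)}\lesssim\rho^{-D}(\rho/\lambda)^{|\mfs|/2}\qquad\text{if }\rho\le\lambda.
$$
\end{lem}

\begin{proof}
The spectral density of $V$ is at most $n!$ times the convolution of those of the $Y_j$. For $a,b>0$ with $a+b<|\mfs|$, we have
$$
\sum_{p'\in\bbZ^d}(\langle p'\rangle+1/\rho)^{a-|\mfs|}\langle p-p'\rangle^{b-|\mfs|}\lesssim(\langle p\rangle+1/\rho)^{a+b-|\mfs|},
$$
as one sees by summing over dyadic shells around $0$ and $p$. Iteration gives the first claim. Summation over $\|p\|\le4/\lambda$ gives the others.
\end{proof}

For $P\in\mcP$ and $\nu>0$, let $W_P^\nu(\psi):=P^\nu(Q_\nu\psi)$, where $P^\nu\in\mcP$ is the Wick ordering of $P$ with respect to the law of $Q_\nu X$. Let $W_P^0(\psi):=\lim_nW_P^{2^{-n}}(\psi)$ on the set of those $\psi$ for which this limit exists in $\mcD'$ for all $P$. By Lemma \ref{lem:spectral} with $\rho=\nu$,
$$
\bbE\|W_m^\nu(X)-W_m^{\nu/2}(X)\|_{H^{-r}}^2\lesssim\nu^{|\mfs|-2[m]}
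$$
for large $r$, so this set has full probability. It is invariant under translations and smooth shifts, because
\begin{align}\label{eq:binomial}
W_m^\nu(\psi+\varphi)=\sum m'(Q_\nu\varphi)\,W_{m''}^\nu(\psi),
\end{align}
where the sum runs over the splittings of the factors of $m$ into two groups. From now on, $W_P$ stands for either $W_P^0$ or $W_P^\eps$, the choice being fixed within each argument.

\begin{lem}\label{lem:wick}
The following hold with exceptional events which do not depend on $P\in\mcP$.
\begin{itemize}
\item[(1)] The supremum of $|W_P(X+\varphi)|_\lambda$ over complex $\varphi$ with $\|\varphi\|_\lambda\le3$ is $\prec\|P\|_\lambda$. In particular, $\tri W_P\tri_\lambda+\Lip_\lambda W_P\prec\|P\|_\lambda$.
\item[(2)] $\|P\|_\lambda\prec\tri W_P\tri_\lambda$.
\item[(3)] Outside a translation invariant negligible event, the $\lambda$-maps $W_P$ with polynomially bounded coefficients are local.
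\end{itemize}
\end{lem}

\begin{proof}
For (1), Lemma \ref{lem:spectral} and Bernstein's inequality show that the $L^r(\bbP)$ norm of $\|Q_tW_m(X)\|_\infty$ is $\lesssim t^{-[m]-|\mfs|/r}$ for all $t\le1$ and $r\ge2$. If $\lambda^{|l|_\mfs}\|\partial^lv\|_\infty\lesssim1$ for each $l$, then for any distribution $V$ and any $M$,
$$
\|Q_{\lambda/2}(vV)\|_\infty\lesssim\sum_{j\ge0}2^{-jM}\|Q_{2^{-j}\lambda}V\|_\infty.
$$
Indeed, for large $j$, the frequencies of $V$ of size $2^j/\lambda$ contribute only through frequencies of $v$ of the same size. We apply this to each term of \eqref{eq:binomial} with $v=\lambda^{[m']}m'(Q_\nu\varphi)$, and take $r$ large. The Lipschitz bound follows from Cauchy's estimate.

For (2), write $P=\sum_nP_n$ according to the number of factors. The part of degree $n$ of the polynomial $\varphi\mapsto W_P(X+\varphi)$ is $\lesssim\tri W_P\tri_\lambda$ on $\mcB_\lambda$. By \eqref{eq:binomial} and the proof of (1), it equals $P_n(Q_\nu\varphi)$ up to a term $\prec\max_{n'>n}\|P_{n'}\|_\lambda$. If $n\ge1$ and $\varphi$ has frequencies in $\|p\|\le1/(n\lambda)$, then $Q_{\lambda/2}P_n(Q_\nu\varphi)=P_n(\varphi)$. For such $\varphi\in\mcB_\lambda$, the rescaled jets $(\lambda^{\Delta+|l|_\mfs}\partial^l\varphi(0))_{|l|\le r}$ fill a fixed neighborhood of zero, as one sees by periodizing polynomials multiplied by a band-limited Schwartz function. Hence $\sup_{\varphi\in\mcB_\lambda}|P_n(Q_\nu\varphi)|_\lambda\gtrsim\|P_n\|_\lambda$, which is trivially true for $n=0$ as well. We conclude by downward induction on $n$.

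For (3), we restrict to the event that $X$ and all the $W_m^0(X)$ have $H^{-r}$ norm at most $1/\eps$. If $\psi=\psi'$ on a ball, then inside the ball $Q_\nu(\psi-\psi')$ and its derivatives decay faster than any power of $\nu$, while the derivatives of $Q_\nu\psi$ and the Wick constants grow polynomially. Hence $W_P^0(\psi)=W_P^0(\psi')$ on the ball. For the same reason, $W_P^\eps(\psi)-W_P^\eps(\psi')$ is negligible on $B(z,\lambda\eps^{-\eta}/2)$ if $\psi=\psi'$ on $B(z,\lambda\eps^{-\eta})$. In both cases the difference has a polynomially bounded $H^{-r}$ norm, so the tail of the kernel of $Q_{\lambda/2}$ contributes a negligible amount.
\end{proof}

By the Borel--Cantelli lemma, along any sequence of scales which decreases at least geometrically, we have almost surely
\begin{align}\label{eq:wickas}
\tri W_P^0\tri_\lambda=\lambda^{o(1)}\|P\|_\lambda.
\end{align}

\subsection{Averages of local functionals}

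The next result is a quantitative relative of the reduction principles of Dobrushin--Major \cite{DM79} and Breuer--Major \cite{BM83}. It requires no continuity of the functional.

\begin{prop}\label{prop:average}
Let $L=\lambda/\mu\ge\eps^{-c}$ for some $c>0$, let $\eta>0$ be small, and put $\sigma=\mu\eps^{-\eta}$. Let $f:\mcD'\to\bbR^N$ be a Borel function with $|f|\le\mu^{-\alpha}$ which depends only on the restriction to $B(0,\sigma)$, and set $f^\sharp(\psi)(x):=f(\tau_x\psi)$. Then there is $R\in\mcP$ with $\|R\|_\mu\lesssim\eps^{-C\eta}$ such that, for every $z$,
$$
\bbP\Big(\lambda^\alpha\big|Q_{\lambda/2}\big(f^\sharp(X)-W_R(X)\big)(z)\big|>\eps^{-C\eta}L^{y_0}\Big)\lesssim\exp(-\eps^{-c'}).
$$
Here $C$ does not depend on $\eta$, while $c'>0$ and the implicit constants may depend on it.
\end{prop}

\begin{proof}
We multiply $f$ by $\mu^\alpha$, so that $|f|\le1$ and the required accuracy becomes $\eps^{-C\eta}L^{-\alpha_*}$. Call an event \emph{rare} if its probability is $\lesssim\exp(-\eps^{-c'})$ for some $c'>0$. Put $\rho=\sigma\eps^{-\eta}$ and $\rho'=\rho\eps^{-\eta}\le\lambda$.

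\step{(1) Decomposition of the field.}
Let $S_0=(1-\chi)S+c_0\chi I$, with $c_0>0$ so small that $S_0\le S$. Then $X$ has the law of $Y^*+Z$, where $Y^*$ and $Z$ are independent stationary Gaussian fields, $Y^*$ has spectral density
$$
\rho^{|\mfs|-2\Delta}S_0(\rho^\mfs p)\asymp(\langle p\rangle+1/\rho)^{2\Delta-|\mfs|}I,
$$
and the spectral density of $Z$ is $\lesssim\langle p\rangle^{2\Delta-|\mfs|}$ and is supported in $\|p\|\le2/\rho$. Since $S_0$ is a smooth symbol, its inverse Fourier transform is smooth away from the origin and decays rapidly with all derivatives. Therefore, multiplying the covariance of $Y^*$ by $w_{0,\rho'}$ changes the spectral density by $O(\eps^M\langle p\rangle^{-M})$ for every $M$. The result is the covariance of a Gaussian field $Y$ with range of dependence $2\rho'$, which we take independent of $Z$. By taking the product over Fourier modes, we see that the law of $Y^*$ has a density with respect to that of $Y$ which is bounded in $L^2$. Hence an event which is rare for the pair $(Y,Z)$ is rare for $(Y^*,Z)$.

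\step{(2) Concentration.}
Set $\bar f(v):=\bbE f(Y+v)$. Given $Z$, the bounded field $f^\sharp(Y+Z)$ has mean $\bar f^\sharp(Z)$ and range of dependence $4\rho'$. Divide $\bbT$ into boxes of size comparable to $\rho'$, and group them into boundedly many classes, each consisting of conditionally independent boxes. The kernel of $Q_{\lambda/2}$ has total mass $\lesssim1$ and mass $\lesssim(\rho'/\lambda)^{|\mfs|}$ on each box. By Hoeffding's inequality, outside a rare event,
\begin{align}\label{eq:hoeffding}
\big|Q_{\lambda/2}\big(f^\sharp(Y+Z)-\bar f^\sharp(Z)\big)(z)\big|\le\eps^{-\eta}(\rho'/\lambda)^{|\mfs|/2}\le\eps^{-C\eta}L^{-\alpha_*}.
\end{align}
By step (1), the same holds with $X=Y^*+Z$ in place of $Y+Z$.

\step{(3) Expansion of the mean.}
Let $w=w_{0,\sigma}$, so that $\bar f(v)=\bar f(wv)$. The spectral density of $Y$ is $\gtrsim(\langle p\rangle+1/\sigma)^{2\Delta-|\mfs|}I$. Hence, for a fixed large $r$, the Cameron--Martin norm for $Y$ satisfies
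$$
\|wv\|_Y\lesssim\max_{|l|\le r}\sigma^{\Delta+|l|_\mfs}\sup_{B(0,2\sigma)}|\partial^lv|.
$$
By the Cameron--Martin formula, $\bar f(v)$ is a series of homogeneous polynomials in $v$, the $j$-th of which is bounded by $\|wv\|_Y^j/\sqrt{j!}$. In particular, $\bar f$ is Lipschitz on $\{\|wv\|_Y\le1\}$. Fix $n\ge r$. Outside a rare event,
$$
\|\partial^lZ\|_\infty\le\eps^{-\eta\Delta/2}\rho^{-\Delta-|l|_\mfs},\qquad |l|\le n.
$$
Then $v=\tau_xZ$ satisfies $\|wv\|_Y\lesssim\eps^{\eta\Delta/2}$ for all $x$. Replacing $v$ by its Taylor polynomial of degree $n-1$ costs $O(\eps^{\eta n})$, and truncating the series at degree $n$ costs $O(\eps^{\eta\Delta n/2})$. We take $n$ so large that both errors are $O(\eps^{|\mfs|})$. Since $\|wx^l\|_Y\lesssim\sigma^{\Delta+|l|_\mfs}$, what remains is a finite sum of monomials $m(Z)(x)$ with deterministic coefficients $\lesssim\sigma^{[m]}$. In Wick ordering this sum, the contraction of $m$ to $m'$ produces a factor $\lesssim\rho^{[m']-[m]}\le\sigma^{[m']-[m]}$. Thus, outside a rare event,
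\begin{align}\label{eq:meanexpansion}
\bar f^\sharp(Z)=\sum_mc_m\wick{m(Z)}+O(\eps^{|\mfs|}),\qquad |c_m|\lesssim\sigma^{[m]}.
\end{align}

\step{(4) Relevant and irrelevant terms.}
If $[m]\ge\alpha_*$, we use the frequency support of $Z$ to lower the exponents $d_j$ in Lemma \ref{lem:spectral} until their sum is $\alpha_*-\eta$. This gives
$$
\|Q_{\lambda/2}\wick{m(Z)}(z)\|_{L^2(\bbP)}\lesssim\rho^{-[m]}(\rho/\lambda)^{\alpha_*-\eta}.
$$
If $[m]<\alpha_*$ and $0<\nu\le\rho$, then $\wick{m(Z)}-W_m^\nu(X)$ is a sum of Wick products, each of which contains a derivative of $Z-Q_\nu X=(1-Q_\nu)X-Y^*$. This field has spectral density $\lesssim(\langle p\rangle+1/\rho)^{2\Delta-|\mfs|}$. By Lemma \ref{lem:spectral}, and a passage to the limit for $\nu=0$,
$$
\big\|Q_{\lambda/2}\big(\wick{m(Z)}-W_m(X)\big)(z)\big\|_{L^2(\bbP)}\lesssim\rho^{-[m]}(\rho/\lambda)^{|\mfs|/2}.
$$
After multiplication by $c_m$, both bounds are $\lesssim\eps^{-C\eta}L^{-\alpha_*}$. A variable in a fixed Wiener chaos exceeds $\eps^{-\eta}$ times its $L^2$ norm only on a rare event. Together with \eqref{eq:hoeffding} and \eqref{eq:meanexpansion}, this proves the claim with $R=\mu^{-\alpha}\sum_{[m]<\alpha_*}c_mm$.
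\end{proof}

We will apply this result to a nonlinear perturbation of $X$. For this we need an elementary finite dimensional form of Ramer's change of variables \cite{Ram74}.

\begin{lem}\label{lem:shift}
Let $\mcV\subset\mcH$ be a finite dimensional space of trigonometric polynomials, and let $T\ge2\dim\mcV$. Let $b:\Omega\to\mcV$ be a Borel map with $\|b\|_\mcH\le1/T$, such that $\|b(X)-b(X')\|_\mcH\le\|X-X'\|_\mcH/T$ whenever $X-X'\in\mcV$. Then, for any Borel set $U\subset\mcD'$,
$$
\bbP\big(X\in\Omega,\ X+b(X)\in U\big)\le2e^2\,\bbP(X\in U)+e^{-T^2/8}.
$$
\end{lem}

\begin{proof}
Write $X=x+X^\perp$, where $x$ is a standard Gaussian vector in $\mcV$ independent of $X^\perp$, and fix $X^\perp$. The map $x\mapsto x+b$ multiplies distances by at least $1-1/T$. It is therefore injective, and it multiplies Lebesgue measure by at least $(1-1/T)^{\dim\mcV}\ge1/2$. If $\|x\|_\mcH\le T$, the Gaussian density at $x+b$ is at least $e^{-2}$ times the density at $x$. Finally, $\bbP(\|x\|_\mcH>T)\le e^{-T^2/8}$.
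\end{proof}

\section{Basic notions of abstract equations}\label{section:abstract}

We now define the class of equations to be classified. Apart from the definitions, this section is deterministic.

\subsection{Admissible nonlinearities}

\begin{defi}\label{def:admissible}
A translation invariant Souslin set $F\subset\mcD'\times\mcD'$ is an \emph{admissible nonlinearity} if there are exponents $\kappa>y_0$ and $\kappa'>0$, and translation invariant Borel sets $\Omega_\lambda\subset\mcD'$ which increase to a set of full probability as $\lambda\downarrow0$, with the following properties.
\begin{itemize}
\item[(i)] (Subcritical solvability) For every $\psi\in\Omega_\lambda+\mcB_\lambda$, there is exactly one $g=:G_\lambda(\psi)$ such that
\begin{align}\label{eq:problem}
(\psi+K_\lambda g,\,g)\in F,\qquad |g|_\mu\le\mu^\kappa\quad\text{for all }\mu\le\lambda.
\end{align}
\item[(ii)] (Stability) $\Lip_\lambda G_\lambda\le\lambda^{\kappa'}$ on $\Omega_\lambda$.
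\item[(iii)] (Locality) The family $(G_\lambda)$, indexed by $\eps=\lambda$, is local.
\end{itemize}
\end{defi}

A map with a Souslin graph is Borel \cite[Theorem 14.12]{Kec95}, so $G_\lambda$ is a $\lambda$-map. The sets $\Omega_\lambda$ may be empty for large $\lambda$. The zero nonlinearity $\mcD'\times\{0\}$ is admissible.

\begin{rem}\label{rem:meaning}
Suppose that $K=\mcL^{-1}$ and that $X=K\xi$ up to a constant. The bound in \eqref{eq:problem} says that $g$ has H\"older regularity $-\alpha+\kappa$, while $\xi$ has regularity just below $-\alpha$. For white noise we have $y_0=0$, so any positive gain is allowed. If $(u,g)\in F$ solves $\mcL u=g+\xi$ and $|g|_\mu=o(\mu^\kappa)$, then $\varphi=u-X-K_\lambda g$ equals $KQ_\lambda g$ up to a constant. A dyadic decomposition shows that $\|\varphi\|_\lambda\to0$. Hence $g=G_\lambda(X+\varphi)$ for small $\lambda$, so the maps $G_\lambda$ describe all such solutions. The strong norm on $\varphi$ only makes the assumptions weaker. Property {\rm(iii)} cannot be dropped, since Fourier multipliers with homogeneous symbols of small positive degree give an infinite dimensional family satisfying {\rm(i)} and {\rm(ii)}.
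\end{rem}

\begin{defi}\label{def:leading}
Two admissible nonlinearities $F,\tilde F$ are \emph{equivalent} if, almost surely, $G_\lambda=\tilde G_\lambda$ on $X+\mcB_\lambda$ for all small $\lambda$. A nonzero homogeneous $P\in\mcP$ of exponent $\gamma$ is the \emph{leading term} of the pair $(F,\tilde F)$ if, for some $c>0$, almost surely
$$
\tri G_\lambda-\tilde G_\lambda-W_P^0\tri_\lambda=O(\lambda^{\gamma+c}),\qquad\lambda\downarrow0.
$$
\end{defi}

By \eqref{eq:wickas}, a pair has at most one leading term, and an equivalent pair has none.

\subsection{Effective forces}

Given one or two admissible nonlinearities, we fix three parameters. First, from now on $\kappa$ denotes a number greater than $y_0$ which is at most their exponents in \eqref{eq:problem} and is smaller than the exponent of every relevant monomial. Second, $\kappa_0\in(0,\kappa/2]$ is at most their exponents $\kappa'$. Third, $\theta>0$ satisfies
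$$
100\,\theta\,(\alpha+|\mfs|+1)\le\kappa_0\wedge(\kappa-y_0).
$$
We also fix $A\ge2$ with $A^{-\Delta}\le1/4$. All scales below are sufficiently small. A pair of scales $\mu<\lambda$ is a \emph{step} if $L=\lambda/\mu\in[A,\mu^{-2\theta}]$. For a step we put $q:=\mu^{\kappa_0/2}$. Then
\begin{align}\label{eq:q}
\mcB_\lambda\subset\tfrac14\mcB_\mu,\qquad L^\beta\mu^{\kappa_0}=o(q),\qquad q\le L^{-25(\alpha+|\mfs|+1)}.
\end{align}

\begin{defi}
An \emph{effective force} at scale $\mu$ is a $\mu$-map $G$ with $\tri G\tri_\mu\le\mu^{\kappa_0}$ and $\Lip_\mu G\le\mu^{\kappa_0}$ on $\Omega$.
\end{defi}

Let $\mu<\lambda$ be a step and $\psi\in\Omega+\frac12\mcB_\mu$. By \eqref{eq:basic} and \eqref{eq:q}, the map $a\mapsto K_{\lambda,\mu}G(\psi+a)$ sends $\frac12\mcB_\mu$ to $q\mcB_\mu$ and is $q$-Lipschitz. Let $a(\psi)$ be its unique fixed point. Following \cite{Kup16}, we define
$$
\mcR_\lambda G(\psi):=G\big(\psi+a(\psi)\big),\qquad\text{so that}\quad a(\psi)=K_{\lambda,\mu}\mcR_\lambda G(\psi).
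$$
We omit $\lambda$ when $\lambda=\mu^{1-\theta}$. If $F$ is admissible, then $G_\mu$ is an effective force and
\begin{align}\label{eq:consistent}
G_\lambda=\mcR_\lambda G_\mu\quad\text{on }\Omega_\lambda+\mcB_\lambda.
\end{align}
Indeed, $g=G_\lambda(\psi)$ satisfies $K_{\lambda,\mu}g\in q\mcB_\mu$ and solves \eqref{eq:problem} at scale $\mu$ with the datum $\psi+K_{\lambda,\mu}g$.

\begin{lem}\label{lem:step}
Let $\mu<\lambda$ be a step, and let $G,\tilde G$ be effective forces at scale $\mu$ on $\Omega$, with fixed points $a,\tilde a$.
\begin{itemize}
\item[(1)] $\|a(\psi)-a(\psi')\|_\mu\le8q\|\psi-\psi'\|_\mu$ for all $\psi,\psi'\in\Omega+\frac14\mcB_\mu$ whose difference is smooth.
\item[(2)] If $G$ is local, then $\mcR_\lambda G$ is local at scale $\lambda$, even on the larger domain $\Omega+\frac14\mcB_\mu$.
\item[(3)] Let $W$ be a $\mu$-map, $E=G-\tilde G-W$, and $\omega=\tri W\tri_\mu+\Lip_\mu W$. For $X\in\Omega$ and $\psi\in X+\frac14\mcB_\mu$,
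\begin{align}\label{eq:linear}
\big|\mcR_\lambda G(\psi)-\mcR_\lambda\tilde G(\psi)-W(\psi)-E\big(\psi+\tilde a(\psi)\big)\big|_\lambda\lesssim L^\alpha q\,(\omega+\tri E\tri_\mu).
\end{align}
In particular,
\begin{align}\label{eq:crude}
\tri\mcR_\lambda G-\mcR_\lambda\tilde G-W\tri_\lambda\lesssim L^\alpha(\tri E\tri_\mu+q\omega).
\end{align}
\end{itemize}
\end{lem}

\begin{proof}
For (1), if $\|\psi-\psi'\|_\mu>1/4$ we use $\|a\|_\mu\le q$. Otherwise both data lie in $X+\frac12\mcB_\mu$ for the same $X\in\Omega$, and $b:=a(\psi)-a(\psi')$ satisfies $\|b\|_\mu\le q(\|\psi-\psi'\|_\mu+\|b\|_\mu)$.

For (2), let $\psi=\psi'$ on $B(z,t_0)$ with $t_0=\lambda\eps^{-\eta}$, and define $b$ as above. Put $s=\lambda\eps^{-\eta/2}$ and $n(t)=\mu^\Delta\sup_{B(z,t)}|b|$. We omit negligible terms. Let $t\le t_0$, $x\in B(z,t-3s)$, and $w=w_{x,s}$. Since $b=Q_{\mu/2}b$, the decay of the kernel gives $\|wb\|_\mu\lesssim n(t)$. (The constants for the $l$-th derivative of the kernel grow only exponentially in $l$.) The field $\psi'+a(\psi')+wb$ belongs to $\Omega+\mcB_\mu$ and equals $\psi+a(\psi)$ on $B(x,s)$. By the locality and the Lipschitz bound of $G$,
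\begin{align}\label{eq:localstep}
\mu^\alpha\big|Q_{\mu/2}\big(\mcR_\lambda G(\psi)-\mcR_\lambda G(\psi')\big)(x)\big|\lesssim\mu^{\kappa_0}n(t).
\end{align}
The kernel of $K_{\lambda,\mu}$ has mass $\lesssim\lambda^\beta$ and is negligible outside $B(0,s)$. Hence $n(t-4s)\le qn(t)$. Since $t_0/s\to\infty$, we may iterate any fixed number of times, so $n(t_0/2)$ is negligible. Then so is the left side of \eqref{eq:localstep} on $B(z,t_0/4)$. It is bounded everywhere, and we conclude by applying $Q_{\lambda/2}$.

For (3), let $g=\mcR_\lambda G(\psi)$ and $\tilde g=\mcR_\lambda\tilde G(\psi)$. We write
$$
g-\tilde g=(G-\tilde G)(\psi+\tilde a)+e,\qquad e=G(\psi+a)-G(\psi+\tilde a).
$$
Since $a-\tilde a=K_{\lambda,\mu}(g-\tilde g)$, we have $|e|_\mu\le q|g-\tilde g|_\mu$, and therefore $|e|_\mu\le2q\tri G-\tilde G\tri_\mu$. Also $|W(\psi+\tilde a)-W(\psi)|_\mu\le q\omega$. It remains to use \eqref{eq:basic}.
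\end{proof}

We use the scales
$$
\lambda_k:=2^{-(1-\theta)^{-k}},\qquad L_k:=\lambda_k/\lambda_{k+1}=\lambda_{k+1}^{-\theta},
$$
where $k$ is always larger than a fixed constant. We abbreviate $\tri\cdot\tri_{\lambda_k}$ to $\tri\cdot\tri_k$, and similarly for the other norms. By \eqref{eq:crude} with $W=0$, two effective forces at scale $\lambda_{k+1}$ satisfy
\begin{align}\label{eq:growth}
\tri\mcR G-\mcR\tilde G\tri_k\le L_k^{\alpha+1}\tri G-\tilde G\tri_{k+1}.
\end{align}

A \emph{chain} is a finite or infinite sequence of effective forces $G_k$ at consecutive scales $\lambda_k$, defined on a common set $\Omega$, such that $G_k=\mcR G_{k+1}$. For $\lambda\in(\lambda_{k+1},\lambda_k]$, we extend it by $G_\lambda:=\mcR_\lambda G_{k+2}$. By \eqref{eq:consistent}, the solution maps of an admissible nonlinearity arise in this way on each set $\Omega_{\lambda_{k_0}}$.

\begin{lem}\label{lem:chain}
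Let $\lambda\in(\lambda_{k+1},\lambda_k]$, $X\in\Omega$, and $\psi\in X+\mcB_\lambda$. Given $g\in\mcD'$, set $\psi_j=\psi+K_{\lambda,\lambda_j}g$ for the indices $j\ge k+2$ of the chain.
\begin{itemize}
\item[(1)] If $g=G_\lambda(\psi)$, then $\psi_j\in X+\mcB_{\lambda_j}$ and $g=G_j(\psi_j)$ for all such $j$.
\item[(2)] If $|g|_i\le\lambda_i^{\kappa_0}$ for $k+2\le i\le j$ and $g=G_j(\psi_j)$, then $g=G_\lambda(\psi)$. In particular, $G_{\lambda_k}=G_k$.
\item[(3)] For a second chain and $\tilde\psi\in X+\mcB_\lambda$, we have, with a constant depending on $j$,
$$
|G_\lambda(\psi)-\tilde G_\lambda(\tilde\psi)|_j\lesssim\|\psi-\tilde\psi\|_\lambda+\sum_{i=k+2}^j\tri G_i-\tilde G_i\tri_i.
$$
\end{itemize}
\end{lem}

\begin{proof}
Put $\psi_{k+1}:=\psi$. Assertion (1) follows by induction from the definition of $\mcR$. In (2), the bounds on $g$ give $\psi_i-\psi_{i-1}\in\frac12\mcB_{\lambda_i}$, and hence $\psi_i\in X+\mcB_{\lambda_i}$. If $g=G_i(\psi_i)$, then $\psi_i-\psi_{i-1}$ is the fixed point for the datum $\psi_{i-1}$. Thus $g=G_{i-1}(\psi_{i-1})$ if $i>k+2$, and $g=G_\lambda(\psi)$ if $i=k+2$. For (3), the proof of Lemma \ref{lem:step}-(3) gives
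$$
|g-\tilde g|_j\le2\big(\tri G_j-\tilde G_j\tri_j+\|\psi_{j-1}-\tilde\psi_{j-1}\|_j\big),
$$
and \eqref{eq:basic} gives $\|\psi_j-\tilde\psi_j\|_j\lesssim\|\psi-\tilde\psi\|_\lambda+|g-\tilde g|_j$. We conclude by induction.
\end{proof}

\subsection{Holomorphic effective forces}

A $\lambda$-map $G$ is a \emph{holomorphic effective force} at $X$ if $\varphi\mapsto\lambda^\alpha Q_{\lambda/2}G(X+\varphi)$ extends holomorphically to the complex ball $\|\varphi\|_\lambda<3$, and the supremum $\tri G\tri_\lambda^*$ of its $L^\infty$ norm on this ball is at most $\lambda^{\kappa_0}$. By Cauchy's estimate, this implies $\Lip_\lambda G\le\lambda^{\kappa_0}$. The next lemma shows that bounds for real $\varphi$ suffice to propagate this property.

\begin{lem}\label{lem:holomorphic}
If $G$ is a holomorphic effective force at scale $\lambda_{k+1}$, then $\mcR G$ has a holomorphic extension as above, and
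$$
\tri\mcR G\tri_k^*\lesssim\tri\mcR G\tri_k+\lambda_k^\kappa.
$$
Hence $\mcR G$ is a holomorphic effective force at every $X$ where $\tri\mcR G\tri_k\le\lambda_k^{3\kappa/4}$.
\end{lem}

\begin{proof}
Let $\mu=\lambda_{k+1}$. The fixed point problem involves only $Q_{\mu/2}G$, and it can be solved by iteration for complex $\varphi$ with $\|\varphi\|_\mu<1/2$. This gives a holomorphic extension to $\|\varphi\|_k<L_k^\Delta/2$ which is bounded by $CL_k^\alpha\mu^{\kappa_0}\le1$. Let $T$ be its Taylor polynomial of degree $n$ at zero. On $\|\varphi\|_k<3$, the remainder is $\lesssim L_k^{-\Delta n}\le\lambda_k^\kappa$ for a fixed large $n$. For such $\varphi$, the polynomial $(s,t)\mapsto T(s\operatorname{Re}\varphi+t\operatorname{Im}\varphi)$ is $\lesssim\tri\mcR G\tri_k+\lambda_k^\kappa$ on $[-\frac16,\frac16]^2$. Its degree is bounded, so the same estimate holds at $(s,t)=(1,i)$.
\end{proof}

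\section{Rigidity theorem}\label{section:rigidity}

\subsection{Comparison over one step}

The deterministic estimate \eqref{eq:crude} loses a factor $L^\alpha$. We show that, after a Wick polynomial is subtracted, the loss is only $L^{y_0}$.

\begin{prop}\label{prop:comparison}
Let $\lambda=\mu^{1-\theta}$, $L=\lambda/\mu$, $y\ge y_0$, and $\delta\in[\eps^{C_0},1]$ for a fixed $C_0$. Let $G,\tilde G$ be local effective forces at scale $\mu$ on $\Omega$. Suppose that $P\in\mcP$ satisfies $\|P\|_\mu\prec\mu^\kappa$ and
$$
\tri G-\tilde G-W_P\tri_\mu\prec\delta\quad\text{on }\Omega.
$$
Then there is a deterministic $R\in\mcP_y$ with $\|R\|_\mu\prec\delta$ such that
$$
\tri\mcR G-\mcR\tilde G-W_{P+R}\tri_\lambda\prec L^y\delta+L^{-1}\|P\|_\mu\quad\text{on }\Omega.
$$
\end{prop}

\begin{proof}
We may assume $y=y_0$, since by Lemma \ref{lem:wick} the monomials of $R$ with exponent at most $y$ contribute $\prec L^y\delta$. Fix a small $\eta>0$. After removing a negligible translation invariant set from $\Omega$, we may assume that the Wick polynomials are local, that $\tri W_{P'}\tri_\mu+\Lip_\mu W_{P'}\le\eps^{-\eta}\|P'\|_\mu$ for all $P'$, and that $E:=G-\tilde G-W_P$ satisfies $\tri E\tri_\mu\le\eps^{-\eta}\delta$. The map $E$ is local and $\Lip_\mu E\le1$, but its Lipschitz constant need not be comparable to $\delta$. The proof has four steps.

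\step{(1) A local representative.}
Let $\sigma=\mu\eps^{-\eta}$ and $h(\psi)=Q_{\mu/2}E(\psi)(0)$. There is a negligible $t>0$ such that $|h(\psi)-h(\psi')|\le t$ whenever $\psi=\psi'$ on $B(0,\sigma)$. For each component $h^i$ and each integer $j$, the restrictions to $B(0,\sigma)$ of the sets $\{h^i\le jt\}$ and $\{h^i>(j+1)t\}$ are therefore disjoint Souslin sets. By Lusin's theorem \cite[Theorem 14.7]{Kec95}, they are separated by a Borel set. Summing indicators over $j$, we obtain a Borel function $f$ on $\mcD'$ which depends only on the restriction to $B(0,\sigma)$, is bounded by $C\eps^{-\eta}\delta\mu^{-\alpha}$, and satisfies $|f-h|\lesssim t$ on $\Omega+\mcB_\mu$. By translation invariance,
\begin{align}\label{eq:representative}
\|Q_{\mu/2}E(\psi)-f^\sharp(\psi)\|_\infty\lesssim t,\qquad\psi\in\Omega+\mcB_\mu.
\end{align}
Proposition \ref{prop:average} gives $R\in\mcP$ with $\|R\|_\mu\lesssim\eps^{-C\eta}\delta$, and Borel sets $U_z$ with $\bbP(X\in U_z)\lesssim\exp(-\eps^{-c'})$, such that
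\begin{align}\label{eq:goodset}
\lambda^\alpha\big|Q_{\lambda/2}\big(f^\sharp(\psi)-W_R(\psi)\big)(z)\big|\le\eps^{-C\eta}L^{y_0}\delta,\qquad\psi\notin U_z.
\end{align}
We set $\Phi:=\mcR G-\mcR\tilde G-W_{P+R}$ on $\Omega+\frac14\mcB_\mu$.

\step{(2) Reduction to a finite dimensional shift.}
Fix $z$, and fix $\varphi$ supported in $B(z,2\lambda\eps^{-\eta'})$ with $\|\varphi\|_\lambda\lesssim1$. The number $\eta'>0$ will be chosen below. Let $X\in\Omega$, $\psi=X+\varphi$, and $\tilde a=\tilde a(\psi)$. The frequencies of $\tilde a$ lie in $\|p\|\le2/\mu$. Let $\Lambda\subset\bbT$ be a regular grid with $\lceil3(4/\mu)^{\mfs_i}\rceil$ points in the $i$-th direction, and let $e_x$ be the kernel of $Q_{\mu/2}$ centered at $x$, multiplied by the volume of a cell. Then $\tilde a=\sum_{x\in\Lambda}\tilde a(x)e_x$, because the corresponding Riemann sum is exact. We define
$$
\Pi v:=\sum_{x\in\Lambda\cap B(z,\lambda L)}v(x)e_x.
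$$
We have $\|\Pi\tilde a\|_\mu\lesssim q$. Moreover, $\|w(\tilde a-\Pi\tilde a)\|_\mu$ is negligible for $w=w_{z,\lambda L/4}$. The field $\psi+\Pi\tilde a+w(\tilde a-\Pi\tilde a)$ equals $\psi+\tilde a$ on $B(z,\lambda L/4)$. Since $E$ is local and Lipschitz, it follows that
$$
Q_{\lambda/2}\big(E(\psi+\tilde a)-E(\psi+\Pi\tilde a)\big)(z)
$$
is negligible. Also $|W_R(\psi+\Pi\tilde a)-W_R(\psi)|_\lambda\lesssim L^\alpha q\eps^{-\eta}\|R\|_\mu$. We combine these facts with \eqref{eq:linear}, \eqref{eq:representative}, \eqref{eq:goodset}, and $L^\alpha q\le L^{-1}$. If $\psi+\Pi\tilde a\notin U_z$, we obtain
\begin{align}\label{eq:pointwise}
\lambda^\alpha|Q_{\lambda/2}\Phi(X+\varphi)(z)|\lesssim\eps^{-C\eta}\big(L^{y_0}\delta+L^{-1}\|P\|_\mu\big).
\end{align}

\step{(3) Probability of failure.}
The range $\mcV$ of $\Pi$ has dimension $\lesssim L^{2|\mfs|}$. From the spectral density of $X$, we have $\|e_x\|_\mcH\lesssim\mu^\Delta$, so that $\|\Pi v\|_\mcH\lesssim L^{2|\mfs|}\|v\|_\mu$. Conversely, for $v\in\mcV$, the inequalities of Bernstein and Cauchy--Schwarz give
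$$
\|v\|_\mu\lesssim\mu^\Delta\|v\|_\infty\lesssim\mu^\Delta\Big(\sum_{\|p\|\le4/\mu}\langle p\rangle^{2\Delta-|\mfs|}\Big)^{1/2}\|v\|_\mcH\lesssim\|v\|_\mcH.
$$
By Lemma \ref{lem:step}-(1) and \eqref{eq:q}, the map $b(X)=\Pi\tilde a(X+\varphi)$ therefore satisfies the assumptions of Lemma \ref{lem:shift} with $T=L^{3|\mfs|}$. Hence \eqref{eq:pointwise} fails with probability at most
$$
2e^2\,\bbP(X+\varphi\in U_z)+e^{-T^2/8}\le2e^2\,e^{\|\varphi\|_\mcH^2/2}\,\bbP(X\in U_z)^{1/2}+e^{-T^2/8}.
$$
By scaling, $\|\varphi\|_\mcH^2\lesssim\eps^{-\eta'|\mfs|}$. For small $\eta'$, the probability is thus $\lesssim\exp(-\eps^{-c''})$, where $c''>0$ does not depend on $\eta'$.

\step{(4) Uniformity in $z$ and $\varphi$.}
Let $w=w_{z,\lambda\eps^{-\eta'}}$. By Lemma \ref{lem:step}-(2), replacing $\varphi\in\mcB_\lambda$ by $w\varphi$ changes the left side of \eqref{eq:pointwise} negligibly. This side is Lipschitz in $z$, and in $\varphi$ for the norm $\|\cdot\|_\mu$, with polynomially bounded constants. Since $\delta\ge\eps^{C_0}$, it suffices to have \eqref{eq:pointwise} for polynomially many points $z$ and, for each of them, on an $\eps^M$-net of $w\mcB_\lambda$ for $\|\cdot\|_\mu$, where $M$ is fixed and large.

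On $w\mcB_\lambda$, derivatives of order greater than $r$ contribute $\lesssim L^{-r}$ to $\|\cdot\|_\mu$, so only boundedly many derivatives matter. We expand $w\varphi$ in a Fourier series on a box of size comparable to $\lambda\eps^{-\eta'}$. For these derivatives, the frequencies above $\eps^{-\eta'}/\lambda$ are negligible, and there are $\lesssim\eps^{-2\eta'|\mfs|}$ other frequencies. Hence there is a net with at most $\exp(C\eps^{-3\eta'|\mfs|})$ elements. We choose $\eta'$ with $3\eta'|\mfs|<c''$. By a union bound, \eqref{eq:pointwise} holds for all $z$ and all $\varphi\in\mcB_\lambda$ outside a negligible event. Since $\eta$ was arbitrary, the proof is complete.
\end{proof}

\subsection{The leading term of a pair}

\begin{thm}\label{thm:rigidity}
Any two admissible nonlinearities $F,\tilde F$ are either equivalent or have a leading term.
\end{thm}

\begin{rem}
The first step of the proof is a nonlinear counterpart of the uniqueness in the reconstruction theorem \cite{Hai14, Hos23}: a difference of sufficiently high order vanishes. The remaining steps show that the only obstructions to reaching this order are the relevant Wick polynomials.
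\end{rem}

\begin{proof}
We take $W=W^0$. Let $H_\lambda=G_\lambda-\tilde G_\lambda$ on $\Omega_\lambda\cap\tilde\Omega_\lambda$, and let $\gamma\ge\kappa$ be the supremum of all $\gamma'$ such that $\tri H_\lambda\tri_\lambda\prec\lambda^{\gamma'}$.

\step{(1) Differences of high order.}
Suppose that $\gamma>\alpha+1$. By \eqref{eq:growth} and the Borel--Cantelli lemma, for almost every $X\in\Omega_{\lambda_k}\cap\tilde\Omega_{\lambda_k}$,
$$
\tri H_{\lambda_k}\tri_k\le(\lambda_k/\lambda_n)^{\alpha+1}\tri H_{\lambda_n}\tri_n\to0,\qquad n\to\infty.
$$
By Lemma \ref{lem:chain}-(3), $F$ and $\tilde F$ are equivalent. From now on $\gamma$ is finite, so that $\tri H_\lambda\tri_\lambda\prec\lambda^\gamma$.

\step{(2) Running coefficients.}
We apply Proposition \ref{prop:comparison} with $P=0$, $y=y_0$, and $\delta=\mu^\gamma$. Since $L^{y_0}\mu^\gamma=L^{y_0-\gamma}\lambda^\gamma$ and $\gamma>y_0$, there are $c>0$ and $P_\lambda\in\mcP$ such that
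\begin{align}\label{eq:running}
\tri H_\lambda-W_{P_\lambda}\tri_\lambda\prec\lambda^{\gamma+c}.
\end{align}
We decrease $c$ so that $c\le\kappa_0/2$ and no monomial has its exponent in $(\gamma,\gamma+c]$. The probability of $\Omega_\lambda\cap\tilde\Omega_\lambda$ tends to one, so Lemma \ref{lem:wick}-(2) gives $\|P_\lambda\|_\lambda\prec\lambda^\gamma$. By \eqref{eq:crude}, for any $P'\in\mcP$ and $L\in[A,A^2]$,
\begin{align}\label{eq:boundedstep}
\tri H_{L\lambda}-W_{P'}\tri_{L\lambda}\lesssim\tri H_\lambda-W_{P'}\tri_\lambda+\lambda^{\kappa_0/2}\big(\tri W_{P'}\tri_\lambda+\Lip_\lambda W_{P'}\big).
\end{align}
We use this with $P'=P_\lambda$ and $L=A$, and compare it with \eqref{eq:running} at scale $A\lambda$. By Lemma \ref{lem:wick}, the coefficients $c_m(\lambda)$ of $P_\lambda$ satisfy
$$
|c_m(\lambda)|\prec\lambda^{\gamma-y(m)},\qquad|c_m(A\lambda)-c_m(\lambda)|\prec\lambda^{\gamma+c-y(m)}.
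$$

\step{(3) Convergence of the coefficients.}
Let $\lambda=A^{-n}$. If $y(m)>\gamma+c$, summation from a fixed scale down to $\lambda$ gives $|c_m(\lambda)|\prec\lambda^{\gamma+c-y(m)}$. If $y(m)\le\gamma$, then $c_m(\lambda)$ converges to a limit $c_m$ with error $\prec\lambda^{\gamma+c-y(m)}$, and $c_m=0$ when $y(m)<\gamma$. Thus $P:=\sum_{y(m)=\gamma}c_mm$ satisfies
$$
\tri H_\lambda-W_P\tri_\lambda\prec\lambda^{\gamma+c}
$$
along this sequence, and then for all $\lambda$ by \eqref{eq:boundedstep}. The definition of $\gamma$ forces $P\neq0$. Finally, the Borel--Cantelli lemma along $A^{-n}$ and \eqref{eq:boundedstep} give the almost sure bound $O(\lambda^{\gamma+c/2})$.
\end{proof}

\section{Classification theorem}\label{section:classification}

It remains to relate admissible nonlinearities to polynomial equations. Both directions follow from one statement about the tuning of counterterms.

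\subsection{Tuning the counterterms}

We fix an integer $J$ with $(1-\theta)^J(\alpha+1)\le\theta/6$, and consider families indexed by $\eps=\lambda_n$. Let $\Theta_n\supset\Theta_{n-1}\supset\dots\supset\Theta_{n-J}$ be translation invariant Borel sets. Estimates at the scale $\lambda_k$ are always understood on $\Theta_k$. We assume nothing about the probabilities of these sets.

Let $G^\circ$ be a local holomorphic effective force at scale $\eps$ on $\Theta_n$, with $\tri G^\circ\tri_\eps^*\lesssim\eps^\kappa$. For $P\in\mcP$ with $\|P\|_\eps\le1$, the \emph{flow} of $P$ is defined, outside the event of Lemma \ref{lem:wick}-(3), by
$$
G_n^P:=G^\circ+W_P,\qquad G_k^P:=\mcR G_{k+1}^P.
$$
For a given $X$, the flow is \emph{alive at $k$} if $G_n^P,\dots,G_k^P$ are holomorphic effective forces at $X$. The map $G_k^P$ is defined wherever the flow is alive at $k+1$. By Lemma \ref{lem:step}-(2), it is local for $k\ge n-J$, uniformly in $P$.

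We say that $P$ is \emph{tame up to $k$} if $\|P\|_\eps\prec\eps^\kappa$ and, for each $k\le j\le n$, the flow is alive at $j$ outside a negligible subset of $\Theta_j$ and $\tri G_j^P\tri_j\prec\lambda_j^\kappa$. By Lemma \ref{lem:wick}, the first condition implies tameness up to $n$. By Lemma \ref{lem:holomorphic}, tameness up to $k+1$ and $\tri G_k^P\tri_k\prec\lambda_k^\kappa$ imply tameness up to $k$.

Finally, let $y\ge y_0$, and let $\delta$ be bounded below by a power of $\eps$. We assume that
$$
\delta_k:=\delta\,(\lambda_k/\eps)^y\le\lambda_k^\kappa,\qquad n-J\le k\le n.
$$

\begin{lem}\label{lem:control}
Let $n-J\le k<n$, let $P$ be tame up to $k+1$, and let $R\in\mcP_y$ satisfy $\|R\|_{k+1}\prec\delta_{k+1}$. Then there is $P'\in P+\mcP_y$, tame up to $k+1$, such that $\|P'-P\|_\eps\prec\delta$ and
$$
\tri G_j^{P'}-G_j^P\tri_j\prec\delta_j\quad(k<j\le n),\qquad\tri G_k^{P'}-G_k^P-W_R\tri_k\prec\delta_k.
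$$
\end{lem}

\begin{proof}
We use downward induction on $k$, for all choices of $\delta$ simultaneously. For $k=n-1$, we take $P'=P+R$ and apply \eqref{eq:crude} with $W=W_R$ and $E=0$.

Assume the statement for $k$. Let $P$ be tame up to $k$ and let $\|R\|_k\prec\delta_k$. We may assume $\mcP_y\neq\{0\}$. Let $y_+>y$ be the smallest exponent in $\mcP_y$, and put $\vartheta=L_k^{y-y_+}$, which is a positive power of $\eps$. Then
$$
\|R\|_{k+1}\le L_k^{-y_+}\|R\|_k\prec\vartheta\delta_{k+1}.
$$
The statement for $k$, with $\vartheta\delta$ in place of $\delta$, gives $P_1$ such that $\tri G_k^{P_1}-G_k^P-W_R\tri_k\prec\vartheta\delta_k$. In particular, $\tri G_j^{P_1}-G_j^P\tri_j\prec\delta_j$ for all $k\le j\le n$, and $P_1$ is tame up to $k$. By Proposition \ref{prop:comparison}, there is $R_1\in\mcP_y$ such that
$$
\|R_1\|_k\prec\vartheta\delta_k,\qquad\tri G_{k-1}^{P_1}-G_{k-1}^P-W_{R-R_1}\tri_{k-1}\prec\delta_{k-1}.
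$$
We repeat this procedure with $(P_1,R_1,\vartheta\delta)$ in place of $(P,R,\delta)$. After $i$ rounds, the last estimate holds with $P_i$ and $R-R_i$, where $\|R_i\|_{k-1}\prec L_{k-1}^\alpha\vartheta^i\delta_k$. For a large $i$ independent of $\eps$, this bound is at most $\delta_{k-1}$. Then $P'=P_i$ proves the statement for $k-1$.
\end{proof}

\begin{prop}\label{prop:shadow}
Let $n'\in\{n-1,n\}$. For $n-J\le k\le n'$, let $\tilde G_k$ be local effective forces on $\Theta_k$ with $\tri\tilde G_k\tri_k\prec\lambda_k^\kappa$, such that $\tilde G_k=\mcR\tilde G_{k+1}$ on $\Theta_k$ for $k<n'$. Suppose that $P$ is tame up to $n'$ and $\tri G_{n'}^P-\tilde G_{n'}\tri_{n'}\prec\delta_{n'}$. Then there is $P'\in P+\mcP_y$, tame up to $n-J$, such that $\|P'-P\|_\eps\prec\delta$ and
$$
\tri G_k^{P'}-\tilde G_k\tri_k\prec\delta_k,\qquad n-J\le k\le n'.
$$
\end{prop}

\begin{proof}
Suppose that some $P''$ has the required properties at all indices greater than $k$. Proposition \ref{prop:comparison} gives $R\in\mcP_y$ with $\|R\|_{k+1}\prec\delta_{k+1}$ and $\tri G_k^{P''}-\tilde G_k-W_R\tri_k\prec\delta_k$. We apply Lemma \ref{lem:control} to $P''$ and $-R$. The new polynomial keeps the previous estimates and also satisfies the one at $k$. Since $\delta_k\le\lambda_k^\kappa$, it is tame up to $k$. The procedure ends after at most $J$ steps.
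\end{proof}

Beyond the index $n-J$, no further tuning is needed.

\begin{lem}\label{lem:continue}
Fix $X$, and let $(\tilde G_k)_{k_0\le k\le n-J}$ be a chain with $\tri\tilde G_k\tri_k\le2\lambda_k^\kappa$ at $X$. If the flow of $P$ is alive at $n-J$ and $\tri G_{n-J}^P-\tilde G_{n-J}\tri_{n-J}\le\eps^{2\theta/3}$, then it is alive at $k_0$ and
$$
\tri G_k^P-\tilde G_k\tri_k\le\eps^{\theta/2}\lambda_k^{\alpha+1},\qquad k_0\le k\le n-J.
$$
\end{lem}

\begin{proof}
By the choice of $J$, we have $\lambda_{n-J}^{-\alpha-1}\le\eps^{-\theta/6}$. As long as the flow is alive at $k+1$, the estimate at $k$ follows from \eqref{eq:growth}. It implies $\tri G_k^P\tri_k\le3\lambda_k^\kappa$, so the flow is alive at $k$ by Lemma \ref{lem:holomorphic}.
\end{proof}

\subsection{Approximation by classical equations}

\begin{thm}\label{thm:converse}
Let $F$ be an admissible nonlinearity. There are deterministic sequences $\eps_n\downarrow0$ and $P_n\in\mcP$, and $\kappa_0>0$, such that the following holds almost surely for all sufficiently small $\lambda$. For all sufficiently large $n$ and all $\varphi\in\mcB_\lambda$, the classical equation
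\begin{align}\label{eq:classical}
u_n=X+\varphi+K_\lambda Q_{\eps_n}g_n,\qquad g_n=P_n(Q_{\eps_n}u_n)
\end{align}
has exactly one solution such that $|g_n|_{\eps_j}\le\eps_j^{\kappa_0}$ whenever $\eps_n\le\eps_j\le\lambda$. Moreover,
$$
Q_{\eps_n}g_n\to g:=G_\lambda(X+\varphi),\qquad u_n\to X+\varphi+K_\lambda g
$$
in $\mcD'$, uniformly in $\varphi\in\mcB_\lambda$.
\end{thm}

\begin{rem}
In the situation of Remark \ref{rem:meaning}, it follows that every solution of $\mcL u=F(u)+\xi$ considered there is a limit of solutions of
$$
\mcL u_n=Q_{\eps_n}P_n(Q_{\eps_n}u_n)+\xi+r_n,
$$
where $r_n=Q_\lambda(g-g_n)$ is a trigonometric polynomial of fixed degree which tends to zero.
\end{rem}

\begin{proof}
Let $\eps_n=\lambda_n$ and $W=W^\eps$. We apply Proposition \ref{prop:shadow} with
$$
G^\circ=0,\quad P=0,\quad n'=n,\quad\tilde G_k=G_{\lambda_k},\quad\Theta_k=\Omega_{\lambda_k},\quad y=y_0,\quad\delta=\eps^\kappa.
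$$
Since $y_0<\kappa$, we have $\delta_k\le\lambda_k^\kappa$ and $\delta_k\le\eps^{\kappa-y_0}\le\eps^\theta$. Let $G_k^{(n)}$ be the flow of the resulting polynomial $P'$, and let $P_n=(P')^\eps$ be its Wick ordering. By the Borel--Cantelli lemma and Lemma \ref{lem:continue}, for almost every $X\in\Omega_{\lambda_{k_0}}$ and all large $n$, this flow is alive at $k_0$ and
\begin{align}\label{eq:flowconvergence}
\tri G_k^{(n)}-G_{\lambda_k}\tri_k\le\eps_n^{\theta/2}\lambda_k^{\alpha+1},\qquad k_0\le k\le n-J.
\end{align}

Let $\lambda\in(\lambda_{k+1},\lambda_k]$ with $k\ge k_0$, and let $\psi=X+\varphi$. Since $K_\lambda Q_{\eps_n}=K_{\lambda,\eps_n}$, equation \eqref{eq:classical} reads $g_n=G_n^{(n)}(\psi_n)$ in the notation of Lemma \ref{lem:chain}. By that lemma, $g_n=G_\lambda^{(n)}(\psi)$ is a solution, it satisfies the stated bounds for $j\ge k+2$, and it is the only solution which does. The bounds for $j\in\{k,k+1\}$ follow from \eqref{eq:basic} and $|g_n|_{k+2}\le2\lambda_{k+2}^\kappa$.

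By \eqref{eq:flowconvergence} and Lemma \ref{lem:chain}-(3), each Fourier coefficient of $g_n$ converges to that of $g$, uniformly in $\varphi$. The bounds $|g_n|_j\le1$ show that the Fourier coefficients of $Q_{\eps_n}g_n$ are bounded by a polynomial in $p$ independent of $n$ and $\varphi$. This gives the convergence in $\mcD'$.
\end{proof}

\begin{cor}\label{cor:analytic}
After removal of a translation invariant null set from the sets $\Omega_\lambda$, each $G_{\lambda_k}$ is a holomorphic effective force with $\tri G_{\lambda_k}\tri_k^*\lesssim\lambda_k^\kappa$.
\end{cor}

\begin{proof}
By \eqref{eq:flowconvergence} and Lemma \ref{lem:holomorphic}, $\tri G_k^{(n)}\tri_k^*\lesssim\lambda_k^\kappa$ for large $n$. These holomorphic maps converge on the real unit ball. By Vitali's theorem on finite dimensional subspaces, they converge pointwise on the complex ball. The limit is bounded and holomorphic on each such subspace, and hence holomorphic.
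\end{proof}

\subsection{Existence and classification}

\begin{thm}\label{thm:existence}
Let $F$ be admissible and let $P\in\mcP$ be nonzero and homogeneous. Then there is an admissible nonlinearity $F'$ such that $P$ is the leading term of $(F',F)$.
\end{thm}

\begin{proof}
Let $\gamma>\kappa$ be the exponent of $P$. Choose $c\in(0,\theta)$ such that no monomial has its exponent in $(\gamma,\gamma+c]$. We take $W=W^0$, $y=\gamma$, and $G^\circ=G_{\lambda_n}$, which is allowed by Corollary \ref{cor:analytic}.

\step{(1) Construction of the counterterms.}
We construct $R_n\in\mcP_\gamma$ with $\|R_n\|_n\le\lambda_n^{\gamma+c}$ recursively, starting from $R_{n_0}=0$. Let $G_k^{(n)}$ be the flow which starts at scale $\lambda_n$ from $G_{\lambda_n}+W_{P+R_n}$. Given $R_{n-1}$, let $\eps=\lambda_n$ and $\Theta_n=\Omega_{\lambda_n}$. For $k<n$, let $\Theta_k$ be the set of $X\in\Omega_{\lambda_k}$ for which $G^{(n-1)}$ is alive at $k$ and $\tri G_j^{(n-1)}\tri_j\le2\lambda_j^\kappa$ for $k\le j<n$.

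Consider the flow of $P+R_{n-1}$ started at scale $\eps$. We have $\|P+R_{n-1}\|_\eps\lesssim\eps^\gamma$. By \eqref{eq:consistent} and \eqref{eq:crude} with $E=0$,
$$
\tri G_{n-1}^{P+R_{n-1}}-G_{n-1}^{(n-1)}\tri_{n-1}\prec L_{n-1}^{-1}\eps^\gamma=\eps^{\gamma+\theta}=:\delta.
$$
Since $\delta_k=\eps^\theta\lambda_k^\gamma\le\lambda_k^\kappa$, Proposition \ref{prop:shadow} applies with $n'=n-1$ and $\tilde G_k=G_k^{(n-1)}$. It gives $R_n\in\mcP_\gamma$ such that
$$
\|R_n-R_{n-1}\|_\eps\prec\eps^{\gamma+\theta},\qquad\tri G_k^{(n)}-G_k^{(n-1)}\tri_k\prec\eps^\theta\lambda_k^\gamma\quad(n-J\le k<n).
$$
The assumptions of the proposition hold uniformly over all $R_{n-1}$ with $\|R_{n-1}\|_{n-1}\le\lambda_{n-1}^{\gamma+c}$, and hence so do these estimates. Every exponent in $\mcP_\gamma$ exceeds $\gamma+c$, so $\|R_{n-1}\|_\eps=o(\eps^{\gamma+c})$. Thus $\|R_n\|_\eps\le\eps^{\gamma+c}$ if $n_0$ is large, and the recursion continues.

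\step{(2) Convergence of the flows.}
By step (1) and Lemmas \ref{lem:wick} and \ref{lem:continue}, there are negligible translation invariant sets $\mcN_n$ with the following properties. On $\Omega_{\lambda_n}\setminus\mcN_n$, the flow $G^{(n)}$ is alive at $n$, and
$$
\tri W_P\tri_n\le\lambda_n^\kappa/2,\qquad\tri W_{R_n}\tri_n\le\lambda_n^{\gamma+c/2}.
$$
For every $k<n$, on $\Theta_k\setminus\mcN_n$ the flow $G^{(n)}$ is alive at $k$, and
\begin{align}\label{eq:cauchy}
\tri G_k^{(n)}-G_k^{(n-1)}\tri_k\le\lambda_n^{\theta/2}\lambda_k^\gamma.
\end{align}
For large $k_0$, let $\Omega_{k_0}'=\Omega_{\lambda_{k_0}}\setminus\bigcup_{n\ge k_0}\mcN_n$. These sets increase to a set of full probability. We claim that on $\Omega_{k_0}'$, for all $n\ge k\ge k_0$, the flow $G^{(n)}$ is alive at $k$ and
\begin{align}\label{eq:telescope}
\tri G_k^{(n)}-G_{\lambda_k}-W_P\tri_k\le\lambda_k^{\gamma+c/2}+\lambda_k^\gamma\sum_{j=k+1}^n\lambda_j^{\theta/2}\lesssim\lambda_k^{\gamma+c/2}.
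\end{align}
This is clear for $k=n$. If it holds for $n-1$, then $\tri G_k^{(n-1)}\tri_k\le2\lambda_k^\kappa$ for $k_0\le k<n$. Hence $X\in\Theta_{k_0}$, and \eqref{eq:cauchy} gives the claim for $n$.

By \eqref{eq:cauchy} and Lemma \ref{lem:chain}-(3), for $\psi\in\Omega_k'+\mcB_{\lambda_k}$ each Fourier coefficient of $G_k^{(n)}(\psi)$ converges as $n\to\infty$. Since $|G_k^{(n)}(\psi)|_j\le1$ for $k\le j\le n$, the limits are the Fourier coefficients of a distribution $G_k'(\psi)$. The maps $G_k'$ are effective forces with $\tri G_k'\tri_k\le2\lambda_k^\kappa$. They form a chain, because the continuity in the datum in Lemma \ref{lem:chain}-(3) allows us to pass to the limit in the fixed point equation. They are also local. Indeed, for each $M$ there is an integer $i$ such that $\tri G_k'-G_k^{(k+i)}\tri_k\lesssim\lambda_k^M$ on $\Omega_k'$, and $G_k^{(k+i)}$ is local by $i$ applications of Lemma \ref{lem:step}-(2).

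\step{(3) The limiting nonlinearity.}
Let $F'$ be the set of pairs $(u,g)$ such that, for all sufficiently large $k$,
$$
u-K_{\lambda_k}g\in\Omega_k'+\mcB_{\lambda_k},\qquad g=G_k'(u-K_{\lambda_k}g).
$$
This set is translation invariant and Souslin. For $\lambda\in(\lambda_{k+1},\lambda_k]$, put $\Omega_\lambda'=\Omega_k'$ and $G_\lambda'=\mcR_\lambda G_{k+2}'$. Let $g=G_\lambda'(\psi)$. By Lemma \ref{lem:chain}-(1), we have $(\psi+K_\lambda g,g)\in F'$, and for $\mu\in(\lambda_{j+1},\lambda_j]$ with $j\ge k$,
$$
|g|_\mu\lesssim(\mu/\lambda_{j+2})^\alpha\lambda_{j+2}^\kappa\le\mu^{\kappa-2\theta\alpha}.
$$
Thus $g$ satisfies \eqref{eq:problem} with the exponent $\kappa-3\theta\alpha$, which exceeds $y_0$ and $\kappa_0$. By Lemma \ref{lem:chain}-(2), it is the only solution. Lemma \ref{lem:step}-(1) and \eqref{eq:basic} give $\Lip_\lambda G_\lambda'\le\lambda^{\kappa_0/2}$, and Lemma \ref{lem:step}-(2) gives locality. Hence $F'$ is admissible.

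By \eqref{eq:telescope}, almost surely $\tri G_k'-G_{\lambda_k}-W_P\tri_k=O(\lambda_k^{\gamma+c/2})$. In view of \eqref{eq:wickas}, $F'$ is not equivalent to $F$, and the leading term given by Theorem \ref{thm:rigidity} must be $P$.
\end{proof}

Let $\gamma_1<\dots<\gamma_r$ be the exponents of the relevant monomials, and let $\mcP=\bigoplus_i\mcP^{(i)}$ be the corresponding decomposition. For $1\le i\le r$, we write $F\sim_i\tilde F$ if the two nonlinearities are equivalent or their leading term has exponent greater than $\gamma_i$. We declare all pairs to be related by $\sim_0$.

\begin{thm}\label{thm:classification}
Each $\sim_i$ is an equivalence relation on the admissible nonlinearities, and $\sim_r$ is the equivalence of Definition \ref{def:leading}. The $\sim_i$-classes contained in a given $\sim_{i-1}$-class form an affine space over $\mcP^{(i)}$, in which differences are given by leading terms. Consequently, a choice of base points gives a bijection between $\mcP$ and the set of admissible nonlinearities up to equivalence.
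\end{thm}

\begin{proof}
By Theorem \ref{thm:rigidity} and \eqref{eq:wickas}, $F\sim_i\tilde F$ holds if and only if, for some $c>0$, almost surely $\tri G_\lambda-\tilde G_\lambda\tri_\lambda=O(\lambda^{\gamma_i+c})$ along $\lambda=2^{-n}$. This relation is transitive. No leading term has exponent greater than $\gamma_r$, which identifies $\sim_r$. If $F\sim_{i-1}\tilde F$, there is a unique $P\in\mcP^{(i)}$, possibly zero, such that $G_\lambda-\tilde G_\lambda-W_P^0$ satisfies the same bound. This $P$ is additive in the pair and vanishes exactly when $F\sim_i\tilde F$. For fixed $\tilde F$, it takes every value by Theorem \ref{thm:existence}. Since the zero nonlinearity is admissible, the last assertion follows by induction on $i$.
\end{proof}

The classification respects symmetries. Let $\Gamma$ be a group generated by the sign change $u\mapsto-u$ and by coordinate reflections which commute with $K$ and preserve the law of $X$. We call an admissible $F$ \emph{$\Gamma$-invariant} if $F$ and the sets $\Omega_\lambda$ are invariant.

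\begin{cor}\label{cor:phi43}
Theorems \ref{thm:rigidity}, \ref{thm:converse}, \ref{thm:existence}, and \ref{thm:classification} hold for $\Gamma$-invariant nonlinearities, with $\mcP$ replaced by its subspace of equivariant polynomials. In particular, consider the scalar heat equation with space-time white noise, and nonlinearities which are odd and invariant under spatial reflections.
\begin{itemize}
\item[(1)] In three space dimensions, the admissible ones form a two-parameter family up to equivalence. Each of them is a limit of the equations \eqref{eq:classical} with $P_n(u)=a_nu^3+b_nu$.
\item[(2)] In four or more space dimensions, each admissible one is a limit of linear equations, with $P_n(u)=b_nu$.
\end{itemize}
\end{cor}

\begin{proof}
The group $\Gamma$ is finite, preserves all the norms, and commutes with $Q_\lambda$ and with Wick ordering. If the data of Proposition \ref{prop:comparison} are invariant, its conclusion therefore holds for each conjugate of $R$, and hence for their average. All polynomials in the later proofs are built from this proposition and from the given $P$, and all sets are defined by bounds on the norms. This proves the first assertion. By Example \ref{exam:heat}, the equivariant subspace is spanned by $u$ and $u^3$ when $D=3$. When $D\ge4$, we have $3\Delta\ge\alpha$, and it is spanned by $u$.
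\end{proof}

\end{document}
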